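\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tV}{\widetilde{V}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Generalized KdV equation]{On non-uniqueness of classical solutions of the generalized KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35Q53, 35A02, 35B65}
\keywords{Generalized KdV equation, non-uniqueness, dispersive smoothing.}

\begin{abstract}
We prove that for odd $p\geq15$ and $0\leq s<\frac12-\frac2{p-1}$ there is a dense set of compactly supported data in $H^s$ for which the defocusing equation $\partial_tu+\partial_x^3u=\partial_x(u^p)$ has a continuum of solutions. They are classical for $t>0$, and on an initial time interval they conserve the $L^2$ norm and are strong limits of Schwartz solutions. The upper bound on $s$ is sharp. Existence of a classical solution, in contrast, needs no condition at $-\infty$.
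\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the Cauchy problem for the generalized Korteweg--de Vries (KdV) equation with real data,
\begin{equation}
\begin{cases}
\partial_tu+\partial_x^3u=\partial_x(u^p),\quad x\in\R,\ t>0,\\
u(x,0)=q(x).
\end{cases}\label{gKdV}
\end{equation}
Up to normalization, $p=2$ is the KdV equation. For odd $p$ the problem is defocusing, and Schwartz data produce global Schwartz solutions \cite{Kato}.

Dispersion sends high frequencies to the left, so a rough profile which decays at $+\infty$ is smoothed at once. Kato \cite{Kato} and Kruzhkov--Faminskii \cite{KF} built solutions from rough data on this effect. Cohen--Kappeler \cite{CK} obtained classical solutions of KdV from weighted $L^1$ data and left their uniqueness open. For KdV the answer is now positive. Killip--Visan \cite{KV} proved well-posedness in $H^{-1}$. Grudsky--Rybkin \cite{GR} showed that if $q$ is essentially bounded from below and $\int^\infty x^{5/2}|q|<\infty$, then the solutions with truncated data converge to a classical solution, whatever $q$ does at $-\infty$. Both results use complete integrability.

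For other powers, Ginibre, Tsutsumi and Velo \cite{GT,GTV} proved uniqueness in weighted spaces when the degree of the nonlinearity is low. The problem is globally well-posed in $L^2$ for $p=3$ \cite{HKV} and $p=5$ \cite{Dodson}. For $p\geq5$, Kenig--Ponce--Vega \cite{KPV} proved local well-posedness in $H^s$ whenever
\[
s\geq s_p:=\frac12-\frac2{p-1}.
\]
If $p>5$ then $s_p>0$, and a gap opens. Smoothing still produces solutions from $L^2$ data, but to our knowledge it has not been decided whether the data determine them. This is the analog for \eqref{gKdV} of the uniqueness problem for Leray solutions of the Navier--Stokes equations. We answer it in the negative for all odd $p\geq15$.

\begin{theorem}[Main Theorem]\label{main}
Let $p\geq15$ be odd and $0\leq s<s_p$. The space $H^s(\R)$ has a dense subset, consisting of compactly supported functions which are smooth away from one point, with the following property. For each $q$ in this set there are $T>0$ and solutions $u^\theta\in C^\infty(\R\times(0,\infty))$, $-1\leq\theta\leq1$, of the equation in \eqref{gKdV} such that
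\begin{enumerate}
\item $u^\theta\in C([0,T];H^s)$, $u^\theta(0)=q$, and $\|u^\theta(t)\|_{L^2}=\|q\|_{L^2}$ on $[0,T]$;
\item $u^\theta$ is a limit of Schwartz solutions, both in $C([0,T];H^s)$ and in the topology of $C^\infty(\R\times(0,\infty))$;
\item if $\theta\neq\theta'$ then $u^\theta(t)\neq u^{\theta'}(t)$ for some arbitrarily small $t>0$.
\end{enumerate}
\end{theorem}

By \cite{KPV} no such data exist for $s\geq s_p$, so the scaling exponent is the exact threshold. Our data satisfy the hypotheses of \cite{GR} with any rate of decay. Thus the uniqueness half of the Grudsky--Rybkin theorem is false for \eqref{gKdV}, even among solutions obtained by smooth approximation. The existence half survives, and needs no lower bound on $q$.

\begin{theorem}\label{exist}
Let $p\geq3$ be odd, $q\in L^2_{\rm loc}(\R)$, and $\int_0^\infty x^kq^2\,dx<\infty$ for all $k\geq0$. Then \eqref{gKdV} has a solution $u\in C^\infty(\R\times(0,\infty))$ such that $u(t)\to q$ in $L^2(a,\infty)$ as $t\to0$, for every $a\in\R$.
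\end{theorem}

Let us compare Theorem \ref{main} with earlier negative results and explain its proof. The ill-posedness below $s_p$ in \cite{BKPSV} is a failure of uniform continuity for the focusing equation, and it is derived from solitons. The non-uniqueness results of \cite{Christ,GMPR} concern weak solutions of periodic problems. Our solutions are classical, the equation is defocusing, and there is no force.

We follow the scenario of Jia--\v{S}ver\'ak \cite{JS}, in which a linear mode that vanishes at $t=0$ separates the solutions. It was realized for forced fluid equations in \cite{Vishik,ABC}; see also \cite{DS} for self-similar non-uniqueness in the Ginzburg--Landau equation. The difficulty is to find an unstable background. We do not look for a self-similar one. Instead we first show that the linear equation $\partial_tw+\partial_x^3w=\partial_x(V_0w)$ is unstable when $V_0\geq0$ consists of two point barriers in self-similar motion. We then make a solution of \eqref{gKdV} imitate $V_0$.

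The initial profile is a sum of weak wave packets. Each of them focuses once, as in dispersive blow-up \cite{BS}, at a point on one of the barriers. A long wave feels the many small foci as the potential $V_0$, in the way a finely perforated medium acts as a potential in homogenization theory \cite{MK}. Random signs keep the packets weak away from their foci. A parity condition on their frequencies stops them from generating long waves, which the instability would amplify. Data with infinitely many frequency scales were used for the Navier--Stokes equations in \cite{CP}, with a different mechanism.

Section \ref{notation} fixes notation. Section \ref{linear} treats the linear instability, Section \ref{approx} the approximate solution, and Section \ref{homog} the passage from foci to barriers. Section \ref{onesided} contains the smoothing estimates and the proof of Theorem \ref{exist}. We prove Theorem \ref{main} in Section \ref{proof} and close with some remarks in Section \ref{conclusions}.

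\section{Notations\label{notation}}

We write $\langle x\rangle=(1+x^2)^{1/2}$, $x_\pm=\max(\pm x,0)$ and $\widehat f(\xi)=\int e^{-ix\xi}f\,dx$. The \emph{spectrum} of a function is the support of its Fourier transform in $x$. The relation $A\lesssim B$ means $A\leq CB$, and $A\simeq B$ means $A\lesssim B\lesssim A$. When a large parameter $\lambda$ is present, $A\lessapprox B$ means $A\leq C(\log\lambda)^CB$.

Put $\mathbb L=\partial_t+\partial_x^3$ and $\mathbb S(t)=e^{-t\partial_x^3}$. For $t>0$ the kernel of $\partial_x\mathbb S(t)$ is
\[
K(x,t)=(3t)^{-2/3}\operatorname{Ai}'\big((3t)^{-1/3}x\big).
\]
By the asymptotics of the Airy function,
\begin{equation}
|K(x,t)|\lesssim t^{-2/3}+x_-^{1/4}t^{-3/4}.\label{K}
\end{equation}
For a measure $\nu$ on $\R\times(0,\infty)$ we set
\[
\mathbb K_\nu w(x,t)=\int_{t'<t}K(x-y,t-t')\,w(y,t')\,d\nu(y,t').
\]
Functions are identified with the measures of which they are densities.

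\section{The Airy equation with two moving barriers\label{linear}}

Given $0<z_1<z_2$ and $\kappa>0$, let
\begin{gather*}
X_j(t)=-z_jt^{1/3},\qquad V_0=\kappa t^{-1/3}\sum_{j=1,2}\delta(x-X_j(t)),\\
\Omega=\{(x,t):t>0,\ |x|\leq(z_2+1)t^{1/3}\}.
\end{gather*}
By \eqref{K}, for $(x,t)\in\Omega$ and $0<t'<t$,
\begin{equation}
|K(x-y,t-t')|\lesssim(t^{1/3}+y_+)^{1/4}(t-t')^{-3/4}.\label{K2}
\end{equation}

\begin{proposition}[The unstable mode]\label{mode}
The numbers $z_1,z_2,\kappa$ can be chosen so that the following holds.

{\rm(a)} There is a solution $w^0=\Re\big(t^\gamma\Phi(t^{-1/3}x)\big)$ of $w^0=\mathbb K_{V_0}w^0$ with $\Re\gamma=1/2$, $|\Phi|\leq1$, and
\begin{gather}
\limsup_{t\to0}\,t^{-1/2}\max_j|w^0(X_j(t),t)|>0,\label{nonzero}\\
|\widehat\Phi(\xi)|\lesssim\langle\xi\rangle^{-2},\qquad|\partial_\xi^k\widehat\Phi(\xi)|\leq C_k\langle\xi\rangle^{2k+1}.\label{Phi}
\end{gather}

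{\rm(b)} Let $\beta>1/2$, and let $Y$ be a bounded Borel function on $\Omega\cap\{t\leq t^*\}$ which vanishes for small $t$. If $|Y-\mathbb K_{V_0}Y|\leq t^\beta$ there, then $|Y|\leq C_\beta t^\beta$.
\end{proposition}

\begin{proof}
On the two curves, $\mathbb K_{V_0}$ maps $t^\gamma v$, $v\in\mathbb C^2$, to $\kappa t^\gamma M(\gamma)v$, where
\[
M_{jl}(\gamma)=\int_0^1K(z_l\sigma^{1/3}-z_j,1-\sigma)\,\sigma^{\gamma-1/3}d\sigma.
\]
The matrix $M$ is analytic for $\Re\gamma>0$ and tends to zero as $|\gamma|\to\infty$ there, by \eqref{K} and the Riemann--Lebesgue lemma.

We first make $\det M$ negative at a real point. Let $d_1=0$, $d_2=d=3\pi/2$, $z_j=3r^2+d_j/r$ and $\mu=a+a^3$ with $a>0$. Substitute $\sigma=1-t/r^3$ and use $K(x,t)=r^2K(rx,r^3t)$. By \eqref{K} and dominated convergence,
\[
\lim_{r\to\infty}rM_{jl}(\mu r^3)=h(d_l-d_j),\qquad h(x):=\int_0^\infty e^{-\mu t}K(x-t,t)\,dt.
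\]
We have $\widehat h(\xi)=\zeta/(\zeta^3+\zeta+\mu)$ with $\zeta=i\xi$. The poles are $-a$ and $a/2\pm i(1+3a^2/4)^{1/2}$. The residue theorem gives
\[
h(x)=-\frac{ae^{-ax}}{1+3a^2}\quad(x\geq0),\qquad\lim_{a\to0}h(x)=-\sin x\quad(x<0).
\]
Hence $h(0)^2-h(d)h(-d)=-a+o(a)$. Fix $a$ small and then $r$ large. Then $\det M(\gamma_*)<0$ at $\gamma_*=\mu r^3>1/2$, so the real matrix $M(\gamma_*)$ has a positive eigenvalue.

Let $\kappa$ be the least positive number for which $\det(I-\kappa M(\gamma))$ has a zero in $\Re\gamma\geq1/2$. It exists because $M$ vanishes at infinity. There is no zero with $\Re\gamma>1/2$, since by Hurwitz's theorem it would persist for smaller $\kappa$. Choose $\gamma$ with $\Re\gamma=1/2$ and $v\neq0$ with $v=\kappa M(\gamma)v$, taking $v$ real if $\gamma$ is real. Put
\[
\Phi(x)=\kappa\sum_lv_l\int_0^1K(x+z_l\sigma^{1/3},1-\sigma)\,\sigma^{\gamma-1/3}d\sigma.
\]
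Then $\Phi(-z_j)=v_j$, which gives $w^0=\mathbb K_{V_0}w^0$ and \eqref{nonzero}. Next,
\[
\widehat\Phi(\xi)=i\kappa\xi\sum_lv_l\int_0^1e^{i((1-\sigma)\xi^3+z_l\xi\sigma^{1/3})}\sigma^{\gamma-1/3}d\sigma,
\]
and the second bound in \eqref{Phi} follows by differentiation. For $\sigma\geq C|\xi|^{-3}$ the derivative of the phase is monotone and at least $|\xi|^3/2$ in modulus. The amplitude has bounded variation. So the integral is $O(|\xi|^{-3})$, which gives the first bound. In particular $\Phi$ is bounded, and we rescale $v$ to get $|\Phi|\leq1$.

For (b) we use the half-line Paley--Wiener theorem \cite[Ch.~2, Theorem 4.1]{GLS}: a matrix kernel $k\in L^1(0,\infty)$ has an integrable resolvent if its Laplace transform $\widetilde k$ satisfies $\det(I-\widetilde k(z))\neq0$ for $\Re z\geq0$. As a function of $\log t$, the vector $y=\big(t^{-\beta}Y(X_j(t),t)\big)_j$ obeys $y=k*y+O(1)$ with $\widetilde k(z)=\kappa M(\beta+z)$. Hence $y$ is bounded by a constant depending only on $\beta$. The bound on the rest of $\Omega$ follows from \eqref{K2}.
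\end{proof}

We fix these $z_1,z_2,\kappa$. We will also need a Schwartz approximation of $w^0(\cdot,\tau)$ for small $\tau$. Let $\psi_\tau$ be obtained from it by multiplying $\widehat\Phi$ by $\chi(\tau^{1/10}\xi)$, where $\chi\in C_c^\infty$ equals $1$ near $0$. By \eqref{Phi} and scaling,
\begin{equation}
\begin{gathered}
\|\psi_\tau\|_{L^2}\lesssim\tau^{2/3},\qquad\|\psi_\tau'\|_{L^2}\lesssim\tau^{1/3},\qquad\|x^k\psi_\tau\|_{L^2}\leq C_k\tau^{1/2},\\
\sup_t\|\mathbb S(t)(\psi_\tau-w^0(\cdot,\tau))\|_{L^\infty}\lesssim\tau^{3/5}.
\end{gathered}\label{seed}
\end{equation}

\section{The structure of the approximate solution\label{approx}}

In this section $p$ and $s$ are as in Theorem \ref{main}, and $\epsilon=(s_p-s)/500<10^{-3}$. Three further parameters are chosen in this order: a large integer $J$, a small $\delta_0>0$, and a large integer $n_0$.

\subsection*{A single packet}
By a \emph{cone} we mean a set $\Gamma=\{(-vt,t):t\in\R,\ c\leq v\leq1/c\}$ with $0<c<1$. Let $d(x,t)$ be the distance from $x$ to the section of $\Gamma$ at time $t$. A function is \emph{concentrated} on $\Gamma$ if it and all its derivatives are $O(\langle t\rangle^{-1/2}\langle d\rangle^{-k})$ for every $k$.

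If $\chi\in C_c^\infty(\R\setminus\{0\})$, then $\int\chi(\xi)e^{i(x\xi+t\xi^3)}d\xi$ is concentrated on a cone which depends only on the bounds for $|\xi|$ on $\operatorname{supp}\chi$. This follows from van der Corput's lemma inside the cone and integration by parts outside. It applies in particular to the kernel $K_\chi$ of $\chi(-i\partial_x)\partial_x\mathbb S(t)$, where we take $\chi$ real and even.

Fix a real $f\neq0$ such that $\widehat f$ is smooth and supported within $\delta_0$ of $\{\pm1\}$.

\begin{lemma}\label{packet}
There are real functions $\phi_0=\mathbb S(t)f,\phi_1,\dots,\phi_J$, concentrated on one cone, such that $\phi^\eta=\sum_k\eta^k\phi_k$ satisfies
\[
\mathbb L\phi^\eta-\eta\,\partial_x(\phi^\eta)^p=O(\eta^{J+1}),\qquad0<\eta\leq1,
\]
uniformly on $\R^2$ and with all derivatives. Their spectra lie within $C\delta_0$ of a finite set of odd integers. This set, $C$ and the cone do not depend on $\delta_0$.
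\end{lemma}

\begin{proof}
Solve $\mathbb L\phi_k=\partial_xF_k$, $\phi_k(\cdot,0)=0$, where $F_k$ is the coefficient of $\eta^{k-1}$ in $(\sum_l\eta^l\phi_l)^p$. Both $\phi_k$ and $F_k$ have odd degree $1+k(p-1)$ in $f$, which gives the claim about spectra. For small $\delta_0$ we therefore have $\phi_k=\int_0^tK_\chi(t-t')*F_k(t')\,dt'$ with one fixed $\chi$. For $t'$ between $0$ and $t$,
\[
d(x,t)\leq d(x-y,t-t')+d(y,t'),\qquad\int\langle d(y,t')\rangle^{-2}dy\lesssim\langle t'\rangle.
\]
By induction, $\phi_k$ and its $x$ derivatives are bounded for every $l$ by a multiple of
\[
\langle d\rangle^{-l}\Big|\int_0^t\langle t-t'\rangle^{-1/2}\langle t'\rangle^{1-p/2}dt'\Big|\lesssim\langle t\rangle^{-1/2}\langle d\rangle^{-l}.
\]
Time derivatives are estimated from the equation.
\end{proof}

Given a cone and a large $\lambda$, let $\zeta$ denote a cutoff with uniformly bounded derivatives which equals $1$ for $d\leq\lambda/2$ and $0$ for $d\geq\lambda$.

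\subsection*{Generations of packets}
For $n\geq n_0$ put
\[
N_n=3^n,\qquad T_n=N_n^{-3/(1+30\epsilon)},\qquad\lambda_n=T_n^{-\epsilon},\qquad L_n=N_n^2T_n.
\]
Then $N_n=T_n^{-1/3}\lambda_n^{10}$ and $L_n=T_n^{1/3}\lambda_n^{20}\to0$. The packets of \emph{generation} $n$ will focus during $[T_n,T_{n-1}]$. In the \emph{units of generation} $n$ we measure $x$, $t$, $u$ and potentials in multiples of $N_n^{-1}$, $N_n^{-3}$, $N_n^{2/(p-1)}$ and $N_n^2$, and we drop the index $n$. This change of units preserves \eqref{gKdV} and $V_0$, and both $T_n$ and $L_n$ become $\lambda^{30}$.

Work in these units. Divide the time interval into $\lceil\lambda^{10}\rceil$ equal blocks, of length $D\simeq\lambda^{20}$, and each block into five equal parts. Place $\lceil\lambda^{13}\rceil$ equally spaced times $t_i$ in the second part, and as many in the fourth. Put $x_i=X_1(t_i)$ in the second part and $x_i=X_2(t_i)$ in the fourth. Define
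\begin{gather*}
\mu_i=\frac{\kappa t_i^{-1/3}D}{\lceil\lambda^{13}\rceil},\qquad\eta_i=\frac{\mu_i}{p\iint\phi_0^{p-1}}\simeq\lambda^{-3},\\
u_i=\eta_i^{1/(p-1)}(\zeta\phi^{\eta_i})(x-x_i,t-t_i).
\end{gather*}
There are $\simeq\lambda^{23}$ packets $u_i$, and each solves the equation in \eqref{gKdV} up to $O(\lambda^{-3J})$. The \emph{core} of $u_i$ is
\[
Q_i=\{|x-x_i|+|t-t_i|\leq\lambda^7/\log\lambda\}\subset\Omega.
\]
On $Q_i$ we set
\[
V=p\,u_i^{p-1},\qquad\tV=\lambda^{-3}\langle t-t_i\rangle^{-4}\langle d(x-x_i,t-t_i)\rangle^{-2}.
\]
Doing this in every generation, and putting $V=\tV=0$ off the cores, we obtain two functions with $0\leq V\lesssim\tV$. On $Q_i$,
\begin{equation}
\int\tV dx\lesssim\lambda^{-3}\langle t-t_i\rangle^{-3},\qquad\iint_{Q_i}V=\mu_i\big(1+O(\lambda^{-3})\big).\label{coremass}
\end{equation}

Distinct centers, in one generation or in generations a bounded distance apart, satisfy
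\begin{equation}
|t_i-t_{i'}|\gtrsim\lambda^7,\qquad|x_i-x_{i'}|\lesssim\lambda^{-10}|t_i-t_{i'}|.\label{centers}
\end{equation}
Indeed, the curves have speed $O(\lambda^{-20})$ and are $O(\lambda^{10})$ apart, while a change of curve or of generation takes time $\gtrsim\lambda^{20}$. Consequently, for any fixed cone and large $n_0$,
\begin{equation}
Q_i\cap\big(Q_{i'}+\{d\leq\lambda\}\big)=\emptyset.\label{sep}
\end{equation}

In the original variables let
\[
\Sigma_n(c)=\{0\leq t\leq1,\ \ cL_n-c^{-1}N_n^2t\leq x\leq c^{-1}L_n-cN_n^2t\}.
\]
For small $c$ this set contains the cores of generation $n$, and the supports of its packets for $0\leq t\leq1$. Since $L_n$ decreases and $N_n$ increases geometrically,
\begin{equation}
\Sigma_m(c)\cap\Sigma_n(c)=\emptyset\quad\text{if }|m-n|>\ell(c).\label{disj}
\end{equation}
By \eqref{sep} and \eqref{disj}, all packets other than $u_i$ vanish near $Q_i$.

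\begin{proposition}[Structure of the approximate solution]\label{gas}
There are $c>0$ and smooth real functions $U_n$ on $\R\times[0,1]$, $n\geq n_0$, supported in $\Sigma_n=\Sigma_n(c)$, with
\begin{equation}
\sup_t\|U_n(t)\|_{H^s}\lesssim N_n^{-\epsilon},\label{Hs}
\end{equation}
and with the following property. Let $U=\sum_{m=n_0}^nU_m$, $R=\mathbb LU-\partial_x(U^p)$ and
\[
B_m=N_m^2\lambda_m^{-52}(1+t/T_m)^{-7}.
\]
Then on $\Sigma_m\cap\{t\geq T_n\}$, $n_0\leq m\leq n$,
\begin{gather}
|R|+|\partial_xR|\lesssim N_m^{-10},\label{R}\\
|U|+N_m^{-1}|\partial_xU|+N_m^{-3}|\partial_tU|\lesssim N_m^{2/(p-1)},\label{crude}\\
|U|^{p-2}\big(|U|+N_m^{-1}|\partial_xU|+N_m^{-3}|\partial_tU|\big)\lessapprox B_m+\tV,\label{coef}\\
|pU^{p-1}-V|\lessapprox B_m+\lambda_m^{-3}\tV.\label{UV}
\end{gather}
Here $n_0$ may be arbitrarily large, and the constants do not depend on $n_0,n,m$.
\end{proposition}

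\begin{proof}
Estimates for a function with index $n$ are written in the units of generation $n$. Put
\[
b=\lambda^{-7/2-3/(p-1)},\qquad\omega=(1+t/\lambda^{30})^{-1/2}.
\]
Since $p\geq15$, we have $(b\omega)^{p-1}\leq\lambda^{-52}\omega^{14}$. The sections of $\Sigma_n(c)$ have length $\lesssim\lambda^{30}\omega^{-2}$. Throughout, $\alpha\leq3$.

\emph{Step 1: choice of signs.} Let $U_n^0=\sum\varepsilon_iu_i$, with the sum over generation $n$ and $\varepsilon_i=\pm1$. At a point outside the cores, only packets with $|t-t_i|\gtrsim\lambda^7/\log\lambda$ contribute. Hence, by \eqref{centers},
\begin{equation}
\sum_i|\partial_x^\alpha u_i|^2\lesssim\lambda^{-6/(p-1)}\sum_i\langle t-t_i\rangle^{-1}\lessapprox(b\omega)^2.\label{var}
\end{equation}
For independent uniform signs, Hoeffding's inequality bounds $|\partial_x^\alpha U_n^0|$ at this point by $\log\lambda$ times the square root of \eqref{var}, except with probability $2e^{-(\log\lambda)^2/2}$. Now $N_n$ is a fixed power of $\lambda$. So the size of $\Sigma_n(c)$, the Lipschitz constant of $\partial_x^\alpha U_n^0$, and $1/(b\omega)$ are all bounded by powers of $\lambda$. A union bound over a net of polynomial cardinality gives signs for which
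\begin{equation}
|\partial_x^\alpha U_n^0|\lessapprox b\omega\quad\text{outside the cores of generation }n.\label{rand}
\end{equation}

\emph{Step 2: the correction scheme.} For a family $(U_n)$ put
\[
F_n(U)=\Big(\sum_{m\leq n}U_m\Big)^p-\Big(\sum_{m<n}U_m\Big)^p.
\]
This function vanishes where $U_n$ does. If each $U_m$ is supported in $\Sigma_m(c)$, then by \eqref{disj} it involves only $n-\ell(c)\leq m\leq n$. Let $E_n^0=F_n(U^0)-\sum\varepsilon_iu_i^p$, with the sum over generation $n$. For $0\leq k<J$ define
\begin{gather*}
v_n^{k+1}=\int_0^t(\zeta K_{\chi_k})(t-t')*E_n^k(t')\,dt',\\
U^{k+1}=U^k+v^{k+1},\qquad E_n^{k+1}=F_n(U^{k+1})-F_n(U^k).
\end{gather*}
Here $\zeta$ is adapted to the cone of $K_{\chi_k}$, and $\chi_k$ is chosen as follows.

Call a family $(f_n)$ \emph{negligible} if $\langle x\rangle^l\partial_x^jf_n=O(\lambda^{-l})$ for all $j,l$. Call it \emph{odd} if, up to a negligible family, its spectrum lies within $C\delta_0$ of a finite set of odd multiples of $3^{-\ell}$, where $C$, $\ell$ and the set do not depend on $n$ or $\delta_0$. All our functions have $x$ derivatives and supports of polynomial size in $\lambda$. Hence negligible terms remain negligible under the operations above. Multiplication by $\zeta$ changes a concentrated function negligibly, so $U^0$ is odd by Lemma \ref{packet}.

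A product of $p$ odd families from generations a bounded distance apart is odd. This is because the ratios $N_m/N_n$ are powers of $3$, and a sum of $p$ odd integers is odd. Thus $E^0$ is odd.

Suppose that $U^k$ and $E^k$ are odd and supported in the sets $\Sigma_n(c_k)$. If $\delta_0$ is small, then up to negligible terms the spectrum of $E^k$ lies in a compact subset of $\R\setminus\{0\}$ independent of $\delta_0$. Take $\chi_k=1$ on this set. Then $v^{k+1}$ is odd, and $\mathbb Lv^{k+1}-\partial_xE^k$ is negligible. Also $v_n^{k+1}$ is supported in some $\Sigma_n(c_{k+1})$, with $c_{k+1}$ independent of $\delta_0$. Hence $E^{k+1}$ is odd too. There are only $J$ steps, so one $\delta_0$ serves for all of them. By induction,
\begin{equation}
\mathbb LU_n^k-\partial_xF_n(U^k)=-\partial_xE_n^k+O(\lambda^{23-3J}),\label{resid}
\end{equation}
and this may be differentiated in $x$.

\emph{Step 3: each correction gains a factor $\lambda^{-1}$.} We claim that
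\begin{gather}
|\partial_x^\alpha E_n^k|\lessapprox\lambda^{-k}b\big(\lambda^{-52}\omega^{14}+\lambda^{-6}\tV\big),\label{Ek}\\
|\partial_x^\alpha v_n^k|\lessapprox\lambda^{-k}b\omega\ \text{ everywhere},\qquad|\partial_x^\alpha v_n^k|\lessapprox\lambda^{-k-6}b\ \text{ on the cores}.\label{vk}
\end{gather}
The function $E_n^0$ vanishes on every core, since only one packet is present there. Elsewhere \eqref{var} and \eqref{rand} give $|\partial_x^\alpha E_n^0|\lessapprox(b\omega)^p$. So \eqref{Ek} holds for $k=0$.

Assume \eqref{Ek} for some $k$, and recall that $|\zeta K_{\chi_k}|\lesssim\langle t\rangle^{-1/2}$. The first term in the parentheses in \eqref{Ek} contributes to $v_n^{k+1}$ the factor
\[
\lambda^{-52}\int_0^t\langle t-t'\rangle^{-1/2}\lambda^{30}\omega(t')^{12}dt'\lesssim\lambda^{-7}\omega.
\]
By \eqref{coremass} and \eqref{centers}, the second contributes
\[
\lambda^{-6}\lambda^{-3}\sum_i\langle t-t_i\rangle^{-1/2}\lesssim\lambda^{-1}\omega.
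\]
At a point of a core, \eqref{sep} shows that only this same core contributes to the last sum, and the factor improves to $\lambda^{-9}$. This proves \eqref{vk} for $k+1$.

Each term of $\partial_x^\alpha E_n^{k+1}$ is a product of one derivative of some $v_m^{k+1}$ and $p-1$ derivatives of functions $U_m^k$ or $v_m^{k+1}$. By \eqref{rand}, \eqref{vk} and Lemma \ref{packet}, the product of the latter is $\lessapprox(b\omega)^{p-1}+\tV$. Since $\tV$ is supported on the cores, \eqref{vk} gives \eqref{Ek} for $k+1$.

\emph{Step 4: conclusion.} Take $U_n=U_n^J$ and $c=c_J$. The $F_m$ telescope, so $R$ is the sum over $m\leq n$ of the left sides of \eqref{resid} with $k=J$. For $J$ large in terms of $\epsilon$, \eqref{resid} and \eqref{Ek} give \eqref{R}.

On $\Sigma_m\cap\{t\geq T_n\}$ we have $|\partial_x^\alpha U|\lessapprox b\omega$ off the cores, and $|\partial_x^\alpha(U-\varepsilon_iu_i)|\lessapprox b$ on $Q_i$. Moreover, on $Q_i$,
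\[
|\partial_x^\alpha u_i|^{p-1}\lesssim\tV,\qquad|u_i|^{p-2}b\lesssim\lambda^{-7/2}\tV.
\]
Together with $\partial_tU=-\partial_x^3U+\partial_x(U^p)+R$, these bounds give \eqref{crude}--\eqref{UV}.

Finally, at most one core is present at any time, so $\|U_n(t)\|_{H^1}^2\lessapprox b^2\lambda^{30}+1\lesssim\lambda^{23}$ in the units of generation $n$. In the original variables this implies $\|U_n(t)\|_{H^s}^2\lessapprox N_n^{2(s-s_p)}\lambda_n^{23}$. Since $\lambda_n\leq N_n^{3\epsilon}$, we obtain \eqref{Hs}.
\end{proof}

\section{The homogenization principle\label{homog}}

We return to the original variables. By \eqref{coremass}, each of $V_0,V,\tV$ has mass $\lesssim T_m^{2/3}$ in the strip $T_m\leq t\leq T_{m-1}$. Summing a geometric series, we get for each of these measures $\nu$ and fixed $\beta>-2/3$
\begin{equation}
\int_{t'\leq t}(t')^\beta d\nu\lesssim t^{\beta+2/3}.\label{total}
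\end{equation}

\begin{lemma}\label{kato}
Let $\nu$ be $V_0$, $V$ or $\tV$. Let $(x,t)\in\Omega$, $t\leq T_{n_0}$ and $0<a\leq1/4$. Then
\[
\int_{t'<t}|K(x-y,t-t')|(t')^{1/2}d\nu\lesssim t^{1/2}.
\]
The part of the integral where $t'\leq2at$ or $t'\geq(1-2a)t$ is $\lesssim t^{1/2}(a^{1/4}+t^{\epsilon/2})$.
\end{lemma}

\begin{proof}
The first claim is the case $a=1/4$ of the second. By \eqref{K2}, the kernel is $\lesssim t^{1/12}(t-t')^{-3/4}$ on the support of $\nu$. The range $t'\leq2at$ is handled by \eqref{total}, and the other range is immediate for $V_0$. For $\tV$, note that $\int|K|d\nu$ is scale invariant, and use the units of the generation containing $t$. By \eqref{coremass}, $Q_i$ contributes $\lesssim\lambda^{5/2-3}\langle t-t_i\rangle^{-3/4}$. By \eqref{centers}, the sum over the relevant cores is
\[
\lesssim\lambda^{-1/2}\big(1+\lambda^{-7}(a\lambda^{30})^{1/4}\big)=\lambda^{-1/2}+a^{1/4}.\qedhere
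\]
\end{proof}

\begin{proposition}[Homogenization principle]\label{hom}
Let $\nu$ equal $V_0$ for $t<T_n$ and $V$ for $t\geq T_n$. Let $t^*\leq T_{n_0}$, and suppose that on $\Omega\cap\{t\leq t^*\}$
\[
|w|\leq2t^{1/2},\qquad|w-\mathbb K_\nu w|\leq C_1t^{1/2+\epsilon}.
\]
Then $|w-\mathbb K_{V_0}w|\leq Ct^{1/2+\delta}$ there, where $C$ and $\delta>0$ do not depend on $n,t^*,w$.
\end{proposition}

\begin{proof}
Suppose $|\varphi|+T_m^{1/3}|\partial_x\varphi|+T_m|\partial_t\varphi|\leq1$ on $\Omega\cap\{T_m\leq t\leq T_{m-1}\}$. Within one block, $\varphi$ varies by $O(\lambda_m^{-3})$ over a barrier and the cores centered on it. By \eqref{coremass} and the choice of $\mu_i$, the $V$ mass of these cores equals the $V_0$ mass of this piece of the barrier up to a factor $1+O(\lambda_m^{-3})$. Hence
\begin{equation}
\Big|\int_{T_m\leq t\leq T_{m-1}}\varphi\,d(V-V_0)\Big|\lesssim T_m^{2/3+3\epsilon}.\label{weak}
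\end{equation}

Let $\vartheta$ be smooth, with $0\leq\vartheta\leq1$, $\vartheta=0$ on $(-\infty,1]$ and $\vartheta=1$ on $[2,\infty)$. For $0<a\leq1/4$ let $\mathbb K^a_\nu$ be defined like $\mathbb K_\nu$, but with the kernel
\[
K(x-y,t-t')\,\vartheta\Big(\frac{t-t'}{at}\Big)\vartheta\Big(\frac{t'}{at}\Big).
\]
On $\Omega\times\Omega$ this kernel is $O(t^{-2/3}a^{-C})$. So are its first derivatives, if space derivatives are multiplied by $t^{1/3}$ and time derivatives by $t$. Put $w_a=\mathbb K_\nu^aw$. By \eqref{total} and Lemma \ref{kato},
\[
|w_a|+t^{1/3}|\partial_xw_a|+t|\partial_tw_a|\lesssim a^{-C}t^{1/2},\qquad|w-w_a|\lesssim t^{1/2}(a^{1/4}+t^{\epsilon/2}).
\]
In $(\mathbb K_\nu-\mathbb K_{V_0})w$ we replace both operators by their truncations, and then $w$ by $w_a$. By Lemma \ref{kato} this costs $O(t^{1/2}(a^{1/4}+t^{\epsilon/2}))$. To what remains we apply \eqref{weak} in each generation with $T_m\leq t$. The result is
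\[
|(\mathbb K_\nu-\mathbb K_{V_0})w|\lesssim t^{1/2}\big(a^{1/4}+t^{\epsilon/2}+a^{-C_2}t^{3\epsilon}\big)
\]
with an absolute constant $C_2$. At the given point $(x,t)$ choose $a=\frac14t^{\epsilon/C_2}$.
\end{proof}

\section{One-sided smoothing estimates\label{onesided}}

This section applies to every odd $p\geq3$. The identities below go back to Kato \cite{Kato}; see \cite{Tao} for the sign of the energy flux and \cite{ILP} for the induction on derivatives. The defocusing term removes all dependence on the left half line, by the absorption argument of Brezis \cite{Brezis}.

\begin{proposition}\label{smooth}
Let $u$ be a Schwartz solution with data $q$, and let $a\in\R$, $0<\tau<T$. Every derivative of $u$ is bounded on $[a+1,\infty)\times[\tau,T]$ by a constant which depends only on $p,\tau,T$, the order of the derivative, and finitely many of the moments $\int(x-a)_+^kq^2dx$.
\end{proposition}

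\begin{proof}
For $\rho=(x-a)_+^k$, $k\geq5$,
\[
\frac d{dt}\int\rho u^2+\int\rho'\Big(3u_x^2+\frac{2p}{p+1}u^{p+1}\Big)=\int\rho'''u^2.
\]
For $x-a\geq1$ we have $\rho'''\lesssim\rho$. For $0<x-a<1$, Young's inequality gives $\rho'''u^2\leq\frac12\rho'u^{p+1}+C$, because $k-1\geq2(p+1)/(p-1)$. Hence
\begin{equation}
\int\rho u^2(t)+\int_0^t\!\!\int\rho'(u_x^2+u^{p+1})\leq e^{Ct}\Big(\int\rho q^2+Ct\Big).\label{universal}
\end{equation}
Call $F\geq0$ \emph{controlled} if, for all $a'>a$, $\tau'>0$ and $l$, the integral of $(x-a)^lF$ over $[a',\infty)\times[\tau',T]$ is bounded in terms of these parameters and finitely many moments. By \eqref{universal}, $u^2$, $u_x^2$ and $u^{p+1}$ are controlled.

Now let $\rho=(x-a')_+^k$ and $e=\frac12u_x^2+\frac1{p+1}u^{p+1}$. Then
\[
\frac d{dt}\int\rho e+\int\rho'\Big(u_{xx}^2+pu^{p-1}u_x^2+\tfrac12(u_{xx}-u^p)^2\Big)=\frac12\int\rho'''u_x^2.
\]
Multiply by a cutoff in $t$ vanishing near $0$ and integrate. We find that $u_{xx}^2$ is controlled, and that $u$ is bounded on each set $[a',\infty)\times[\tau',T]$. For $v=\partial_x^ju$, $j\geq2$,
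\[
\frac d{dt}\int\rho v^2+2\int\rho'v_x^2\leq\int(\rho'''+\rho')v^2+\int\Big(\rho'+\frac{\rho^2}{\rho'}\Big)|\partial_x^j(u^p)|^2.
\]
On unit intervals $\|u^p\|_{H^j}\lesssim\|u\|_{L^\infty}^{p-1}\|u\|_{H^j}$. So if the squares of the derivatives up to order $j$ are controlled, then $v_x^2$ is controlled and $\int\rho v^2$ is bounded on $[\tau',T]$. Induction on $j$ bounds all $x$ derivatives, and the equation bounds the others.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Choose $q_n\in C_c^\infty$ converging to $q$ in $L^2((x-a)_+^kdx)$ for all $a,k$. By Proposition \ref{smooth}, a subsequence of the Schwartz solutions converges in $C^\infty(\R\times(0,\infty))$ to a solution $u$. By \eqref{universal} they are bounded in $L^{p+1}$ on compact subsets of $\R\times[0,\infty)$. The equation then shows that $u(t)\to q$ in distributions as $t\to0$. By \eqref{universal} again, $\limsup_{t\to0}\int\rho u^2\leq\int\rho q^2$. So the convergence is strong in $L^2(\rho\,dx)$.
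\end{proof}

\section{Proof of the Main Theorem\label{proof}}

Take any real $q_0\in C_c^\infty$. After a translation it is supported in $(1,\infty)$. For large $n_0$ all $\Sigma_m$ lie in $\{x\leq1\}$. Put
\[
U^\infty=q_0+\sum_{m\geq n_0}U_m\in C([0,1];H^s),\qquad q=U^\infty(\cdot,0).
\]
The function $q$ is compactly supported and smooth away from $0$. By \eqref{Hs}, $\|q-q_0\|_{H^s}\to0$ as $n_0\to\infty$. Hence such data are dense. We now fix $n_0$.

For large $n$ and $|\theta|\leq1$ let
\[
\tau=T_n,\qquad U=q_0+\sum_{m=n_0}^nU_m,\qquad R=\mathbb LU-\partial_x(U^p).
\]
Let $u$ be the Schwartz solution with $u(\tau)=U(\tau)+\theta\psi_\tau$, and let $w=u-U$. Then
\begin{equation}
\mathbb Lw=\partial_xg-R,\qquad g=(U+w)^p-U^p.\label{w}
\end{equation}
Constants below do not depend on $n$ or $\theta$. On the support of $q_0$, the functions $U$ and $R$ are smooth and independent of $t$. On $\Sigma_m$ we have $\langle x\rangle\lesssim N_m^2$. So \eqref{R} and \eqref{crude} give, for $\tau\leq t\leq1$,
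\begin{equation}
\|R\|_{H^1}+\|(\langle x\rangle^{1/2}+|U|^{p-1})R\|_{L^2}\lesssim1.\label{Rn}
\end{equation}

Introduce
\[
G=\frac{(U+w)^{p+1}-U^{p+1}}{p+1}-U^pw,\qquad r=g-pU^{p-1}w.
\]
As $p$ is odd, $G\simeq w^2(|U|+|w|)^{p-1}\simeq wg$. Also $|r|\lesssim|U|^{p-2}w^2+|w|^p$. With $\rho=\langle x\rangle$ put
\[
\mathcal M=\int w^2,\qquad\mathcal E=\int\Big(\frac12w_x^2+G+\frac12\rho w^2\Big).
\]
At time $\tau$ no core is present, and $|U|^{p-1}\lesssim\tau^{-2/3}$ by \eqref{coef}. Thus \eqref{seed} gives $\mathcal M(\tau)\lesssim\tau^{4/3}$ and $\mathcal E(\tau)\lesssim\tau^{2/3}$.

Suppose that on an interval $[\tau,t^*]$, $t^*\leq T_{n_0}$,
\begin{equation}
\mathcal E\leq t^{1/2},\qquad|w|\leq2t^{1/2}\ \text{ in }\Omega.\label{boot}
\end{equation}
By \eqref{seed} both inequalities are strict at $t=\tau$. We improve them in the next two steps.

\emph{Step 1: energy estimates.} The Sobolev inequality gives $\rho^{1/2}w^2\lesssim\mathcal E$, so
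\[
|w|\lesssim(t/\langle x\rangle)^{1/4}.
\]
On $\Sigma_m$, either $t\lesssim T_m\leq N_m^{-2}$ or $|x|\gtrsim N_m^2t$. In both cases $|w|\lesssim N_m^{-1/2}$. By \eqref{crude} it follows that
\begin{equation}
(|U_t|+\rho|U_x|)|w|^{p-2}\lesssim1\label{far}
\end{equation}
everywhere. Since $\partial_wG=g$ and $\partial_UG=r$, equation \eqref{w} yields
\begin{align*}
\frac12\mathcal M'&=\int U_xr-\int wR,\\
\mathcal E'&=\int(U_t+\rho U_x)r-\int(w_xR_x+gR+\rho wR)\\
&\quad-\int\rho'\Big(\frac32w_x^2+wg-G\Big)+\frac12\int\rho'''w^2.
\end{align*}
We estimate the terms containing $r$ by \eqref{coef} and \eqref{far}, and absorb logarithms in a factor $\lambda_m$. From the definition of $B_m$,
\[
\lambda_mN_mB_m\lesssim t^{-1+\epsilon},\qquad\lambda_mN_m^3B_m\lesssim t^{-5/3}.
\]
On the cores, $N_m\simeq t^{-1/3-10\epsilon}$ and $w^2\leq4t$. Using \eqref{Rn} and $\mathcal M^{1/2}\leq t^{-1+\epsilon}\mathcal M+t^{1-\epsilon}$, we obtain
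\begin{align*}
\mathcal M'&\lesssim t^{-1+\epsilon}\mathcal M+t^{1-\epsilon}+t^{2/3-11\epsilon}\int\tV dx,\\
\mathcal E'&\lesssim1+t^{-5/3}\mathcal M+t^{-31\epsilon}\int\tV dx.
\end{align*}
Gronwall's inequality and \eqref{total} now give
\begin{equation}
\mathcal M\lesssim t^{4/3-11\epsilon},\qquad\mathcal E\lesssim t^{2/3-31\epsilon}.\label{ME}
\end{equation}

\emph{Step 2: the long wave near the barriers.} Let $(x,t)\in\Omega$. By Duhamel's formula, \eqref{seed} and \eqref{Rn},
\[
w=\theta\,\mathbb S(t-\tau)w^0(\cdot,\tau)+\int_\tau^tK(t-t')*g(t')\,dt'+O(t^{3/5}).
\]
We have $|r|\lesssim|U|^{p-1}w^2+w^2$ and $|w|\lesssim t^{1/4}$. So \eqref{coef} and \eqref{UV} give
\begin{equation}
|g-Vw|\lesssim t^\epsilon\tV|w|+\sum_m\lambda_mB_m1_{\Sigma_m}|w|+|q_0|^{p-1}|w|+w^2.\label{gV}
\end{equation}
The first term contributes $O(t^{1/2+\epsilon})$ to the Duhamel integral, by Lemma \ref{kato}. By \eqref{K2} and \eqref{ME}, the last two contribute $O(t^{3/4})$.

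Consider the sum in \eqref{gV}. On $\Sigma_m$ we have $y_+\lesssim L_m$, and at time $t'$
\[
\|\lambda_mB_m1_{\Sigma_m}\|_{L^2}\lesssim T_m^{-1/2}\lambda_m^{-21}(1+t'/T_m)^{-6}.
\]
Since $L_m^{1/4}=T_m^{1/12}\lambda_m^5$, it follows that
\[
\sum_m(t^{1/12}+L_m^{1/4})\|\lambda_mB_m1_{\Sigma_m}\|_{L^2}\lesssim t^{1/12}(t')^{-1/2+16\epsilon}.
\]
By \eqref{K2}, the Cauchy--Schwarz inequality and \eqref{ME}, the sum therefore contributes
\[
\lesssim t^{1/12}\int_0^t(t-t')^{-3/4}(t')^{1/6+10\epsilon}dt'\lesssim t^{1/2+10\epsilon}.
\]

Extend $w$ to $t<\tau$ by $w=\theta w^0$, and let $\nu$ be as in Proposition \ref{hom}. Since $w^0=\mathbb K_{V_0}w^0$, the term $\theta\,\mathbb S(t-\tau)w^0(\cdot,\tau)$ is exactly the part of $\mathbb K_\nu w$ which comes from $t'<\tau$. We have thus proved
\[
|w-\mathbb K_\nu w|\lesssim t^{1/2+\epsilon}\quad\text{on }\Omega\cap\{t\leq t^*\}.
\]
Proposition \ref{hom} replaces $\nu$ by $V_0$, with error $O(t^{1/2+\delta})$. The function $Y=w-\theta w^0$ vanishes for $t<\tau$, so Proposition \ref{mode}(b) applies to it and gives
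\begin{equation}
|w-\theta w^0|\lesssim t^{1/2+\delta}\quad\text{on }\Omega\cap\{t\leq t^*\}.\label{asym}
\end{equation}

Recall that $|w^0|\leq t^{1/2}$ and $2/3-31\epsilon>1/2$. So there is $T>0$, independent of $n$ and $\theta$, such that \eqref{ME} and \eqref{asym} strictly improve \eqref{boot} for $t\leq2T$. By continuity, \eqref{ME} and \eqref{asym} hold on all of $[\tau,2T]$.

\emph{Step 3: passage to the limit.} Fix $\theta$, and write $u_n,w_n$ for the functions above. By \eqref{ME},
\[
\|w_n(t)\|_{H^1}+\|\langle x\rangle^{1/2}w_n(t)\|_{L^2}\lesssim t^{1/4}.
\]
For $t\geq t_1>0$, \eqref{coef} bounds $U$ uniformly in $n$, so $\partial_tw_n$ is bounded in $H^{-2}$ by \eqref{w}. By the Arzel\`a--Ascoli theorem, a subsequence of $w_n$ converges in $C([t_1,2T];H^{3/4})$ for every $t_1>0$. The limit $w^\theta$ satisfies \eqref{asym}, and it is continuous at $t=0$ with $w^\theta(0)=0$.

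Together with \eqref{Hs} and the uniform bound $t^{1/4}$ above, this shows that the Schwartz solutions $u_n(\cdot,t+T_n)$ converge in $C([0,T];H^s)$ to
\[
u^\theta=U^\infty+w^\theta.
\]
They conserve the $L^2$ norm, so (1) holds. By \eqref{Hs}, \eqref{seed} and the support of $U$, their initial data have uniformly bounded moments on every right half line. By Proposition \ref{smooth}, a further subsequence converges in $C^\infty(\R\times(0,\infty))$. This extends $u^\theta$ to a global classical solution and proves (2). Finally, by \eqref{asym},
\[
u^\theta-u^{\theta'}=(\theta-\theta')w^0+O(t^{1/2+\delta})\quad\text{in }\Omega,
\]
and (3) follows from \eqref{nonzero}. Theorem \ref{main} is proved.\qed

\section{Conclusions\label{conclusions}}

For odd $p\geq15$ and $0\leq s<s_p$, Theorem \ref{main} shows that the solution map on Schwartz data has no continuous extension to any open subset of $H^s$. This remains so for every time interval $(0,T)$, even if solutions are compared only as distributions. Smooth approximation and conservation of mass thus fail to select a solution. The loss of uniqueness is not caused by roughness of the solutions at positive times, or by their behavior at infinity.

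Grudsky and Rybkin \cite{GR} asked for energy estimates which could replace the conservation laws when the data do not decay at $-\infty$. For the defocusing equations, \eqref{universal} and Proposition \ref{smooth} are such estimates, and they involve no information about the data to the left of $a$. We do not know whether the solution of Theorem \ref{exist} is unique when $q$ is smooth, vanishes for $x>0$ and grows rapidly at $-\infty$.

The restriction $p\geq15$ enters through the bound $b^{p-1}\leq\lambda^{-52}$, which makes the interaction of the unfocused packets weak enough for Step 3 of Proposition \ref{gas}. Uniqueness in $L^2$ holds for $p=3,5$ in the sense of \cite{HKV,Dodson}. The remaining odd powers $p=7,9,11,13$ are not settled here.

\end{document}
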